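# Brauer Characters of the Infinite General Linear Group in the Defining Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all extreme Brauer characters of $GL(\infty,q)$ in the characteristic $p$ dividing $q$. Apart from the regular character, they are explicit products over eigenvalues, with infinitely many continuous parameters, and the parameters are unique. The proof goes through a characteristic $p$ version of the Edrei–Voiculescu theorem on two-sided totally positive sequences.

## 1 Introduction.

Let $q=p^d$, let $G_n=GL(n,q)$, and let $G_\infty$ be the union of these groups under $g\mapsto g\oplus1$. By a theorem of Skudlarek [13], conjectured by Thoma, the extreme complex characters of $G_\infty$ form a countable set. They are the regular character $\delta$ and the products of linear characters with
$$\sigma_k(g)=q^{-k(n-r(g))},\qquad r(g)=\dim\ker(g-1),\quad g\in G_n,\quad k=0,1,\dots$$
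Gnedin and Kerov [8] decomposed these functions on the finite groups, and deduced anew that no other nonzero base can replace $q^{-k}$. Skudlarek's theorem describes the complex representations of $G_n$ in the limit $n\to\infty$. We solve the same problem for representations in characteristic $p$.

Fix an embedding $\overline{\mathbb F}_p^{\times}\subset\mathbb C^\times$. A *Brauer character* of $G_\infty$ is a function $f$ on semisimple elements, with $f(1)=1$, whose restriction to each $G_n$ is a nonnegative combination of irreducible $p$-Brauer characters. These functions form a compact convex set, which contains all pointwise limits of normalized Brauer characters of the $G_n$.

To describe its extreme points, introduce the multisets
$$[m]_j=\{e^{\pi i(m+1-2k)/p^j}:1\le k\le m\}.$$
Write $\theta\in\mathbb Z[1/p]\cap[0,1)$ as a finite sum $\sum_{j\ge1}(m_j-1)p^{-j}$ with $1\le m_j\le p$. Let $S_\theta=[m_1]_1[m_2]_2\cdots$ be the multiset of all $n_\theta=m_1m_2\cdots$ products, and put
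$$P_\theta(x)=\prod_{s\in S_\theta}(1+sx).$$
Call $\theta$ *restricted* if $m_1<p$. A *basic function* is
$$\Phi(x)=e^{\gamma^+(x-1)+\gamma^-(x^{-1}-1)}\prod_{(\theta,b)\in A^+}\frac{P_\theta(bx)}{P_\theta(b)}\prod_{(\theta,b)\in A^-}\frac{P_\theta(b/x)}{P_\theta(b)}.\tag{1}$$
Here $\gamma^\pm\ge0$, and $A^\pm$ are at most countable multisets of pairs with $\theta$ restricted. We require $0<b\le1$ in $A^+$, $0<b<1$ in $A^-$, and
$$M(\Phi):=\gamma^++\gamma^-+\sum_{A^+\sqcup A^-}n_\theta b<\infty.$$

Our main result, Theorem 19, is that *the extreme Brauer characters of $G_\infty$ are $\delta$ and the functions*
$$f(g)=(\det g)^c\prod_{\zeta\in\operatorname{spec}g}\ \prod_{j=0}^{d-1}\Phi_j(\zeta^{p^j}),\tag{2}$$
*where $c\in\mathbb Z/(q-1)$ and the basic functions $\Phi_0,\dots,\Phi_{d-1}$ are arbitrary, and are uniquely determined by $f$.* For example, $P_{(p-2)/p}=1+x+\dots+x^{p-1}$, and taking each $\Phi_j$ to be $(P_{(p-2)/p}/p)^k$ gives $\sigma_k$.

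Formula (1) resembles the description of totally positive two-sided sequences by Edrei [7], and of characters of $U(\infty)$ by Voiculescu [15]. The closest modular work known to us concerns inductive systems, which record composition factors but not their frequencies. See Baranov and Suprunenko [2] for minimal systems in type $A$, and Baranov and Kleshchev [1] and Coulembier [4, 5] for symmetric groups. The polynomials $P_\theta$ with $p\theta\in\mathbb Z$ are related to the simple modules of Mathieu and Papadopoulo [12]. In general the $S_\theta$ are modelled on the simple objects of the higher Verlinde categories [3], whose connection with inductive systems was observed in [4]. We do not use these categories.

Sections 2 and 3 contain preliminaries. In Section 4 we treat polynomials with roots on one circle, and in Section 5 we separate Frobenius twists. In Sections 6 and 7 we use wreath products to pass to a non-archimedean field, where different circles can be examined one at a time. This gives the modular Edrei–Voiculescu theorem, Theorem 16. Section 8 returns to the finite groups. There is no restriction on $p$ or $q$.

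## 2 On simple characters of the algebraic group.

Let $\mathbf G_n=GL(n,\overline{\mathbb F}_p)$. For dominant $\lambda\in\mathbb Z^n$, we write $L_\lambda$ for the simple module and its character, and $s_\lambda$ for the Schur function. A weight is *restricted* if $\lambda_i-\lambda_{i+1}<p$ for all $i$. Partitions are padded with at least one zero, so a partition is restricted exactly when its conjugate is $p$-regular. Let $\Delta$ be the Vandermonde determinant and $St=\Delta(x^p)/\Delta(x)$. We use the following facts [6, 10].

- **(A)** For restricted $\mu$, $L_{\mu+p\nu}(x)=L_\mu(x)L_\nu(x^p)$. Every simple $G_n$-module extends to $\mathbf G_n$.
- **(B)** $L_\lambda$ is $s_\lambda$ plus a combination of lower $s_\mu$ with the same multiset of residues $\mu_i+n-i \bmod p$. The same holds for the indecomposable tilting character $T_\lambda$.
- **(C)** Cut the coordinates into segments. The terms of $L_\lambda$ with the same segment sums as $\lambda$ form the product of the simple characters of the segments. The same holds for $T_\lambda$.
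- **(D)** $St\cdot T_\nu(x^p)$ is an indecomposable tilting character. For partitions, $T_\lambda$ is a symmetric function, and $\prod(1+x_is_j)=\sum L_\lambda(x)T_{\lambda'}(s)$.
- **(E)** The $T_\lambda$ with $p$-regular $\lambda\vdash k$ are the characters of the indecomposable summands of the $k$th tensor power. They are also the Frobenius characteristics of the indecomposable projective $\mathfrak S_k$-modules.

A function $F=\sum c_\lambda L_\lambda$ on the compact torus is *summable* if $\sum|c_\lambda|\dim L_\lambda<\infty$. We call it *positive* if, in addition, all $c_\lambda\ge0$. A positive function normalized by $F(1)=1$ is the generating function of a random weight with exchangeable coordinates.

A Laurent series $\Phi(x)$ is *positive* if all $\Phi^{\otimes n}=\Phi(x_1)\cdots\Phi(x_n)$ are positive. We write $c_\lambda(\Phi)$ for the coefficients of $\Phi^{\otimes n}$. Positivity is preserved by products, by $x\mapsto x^p$ and by $x\mapsto x^{-1}$.

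For restricted $\mu$ set $C_\mu[F]=\sum_\nu c_{\mu+p\nu}L_\nu$. By (A),
$$F(x)=\sum_\mu L_\mu(x)\,C_\mu[F](x^p),\tag{3}$$
where $\mu$ runs over the $p^n$ restricted weights modulo $(p,\dots,p)$.

**Lemma 1.** *If $z$ has distinct coordinates, $C_\mu[F](z)$ is a linear combination of the values $F(x)$, $x^p=z$, with coefficients independent of $F$. Moreover, $F$ determines the $c_\lambda$.*

*Proof.* Symmetric Laurent polynomials separate the $p^n$ points with $x^p=z$. So by (3) the square matrix $(L_\mu(x))$ is invertible. Iterating, $F$ determines $\sum_\nu c_{\lambda+p^j\nu}\dim L_\nu$ for all large $j$, and this tends to $c_\lambda$. $\Box$

Write $\lambda=(c,\dots,c)+\sum p^i\kappa_i$, where the *digits* $\kappa_i$ are restricted and end in zero. A random weight of $L_\lambda$ is
$$(c,\dots,c)+\sum p^iX^{(i)},\tag{4}$$
where the $X^{(i)}$ are independent random weights of the $L_{\kappa_i}$. If $\kappa_i\ne0$, then $\kappa_i$ minus some simple root is a weight. Hence there is $\varepsilon_n>0$ with the following property.

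$(*)$ *If $\kappa_i\neq0$, then for each root $\alpha$ the vector $X^{(i)}$ has two values differing by $\alpha$, each of probability at least $\varepsilon_n$.*

**Lemma 2.** (i) *Positivity is preserved under convergence of random weights in distribution.*

(ii) *If all marginals of an infinite exchangeable sequence are positive, then almost all its de Finetti components are positive series.*

(iii) *If $F$ is positive and $G(x^p)$ is the sum of its terms with all exponents divisible by $p$, then $G$ is positive.*

*Proof.* (i) Let $K$ be a finite set of weights. For all but finitely many $\lambda$, either $L_\lambda$ has no weight in $K$, or it has a nonzero digit with $p^i\alpha\notin K-K$. In both cases its random weight misses $K$ with probability at least $\varepsilon_n$. So tightness of weights implies tightness of highest weights.

(ii) The law of $X_1,\dots,X_n$ given $X_{n+1},\dots,X_{n+k}$ is positive, by restriction to a Levi subgroup. Let $k\to\infty$ and use (i).

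(iii) By Weyl's formula, the part of $St\cdot F$ in the linkage class of $St$ is $St\cdot G(x^p)$. Apply (A) and (B). $\Box$

Part (iii) is the character form of the Frobenius contraction of Gros and Kaneda [9].

## 3 The half-plane property.

Let $\omega\ne1$ be a $p$th root of unity, and let $\mathbb H_\omega=\{w:\operatorname{Re}w>\operatorname{Re}\omega w\}$. An *orbit* will mean a set $\{a,\omega a,\dots,\omega^{p-1}a\}$ with $a\ne0$.

We use Macdonald's operator [11, VI.3] with both parameters equal to $\omega$. It is $D=\Delta^{-1}\sum_i\tau_i\Delta$, where $\tau_i$ multiplies $x_i$ by $\omega$. It acts on $s_\lambda$, and hence by (B) on $L_\lambda$, by the scalar $\sum\omega^{\lambda_i+n-i}$. With $R(x)=H(\omega x)/H(x)$,
$$\frac{DH^{\otimes n}}{H^{\otimes n}}=\sum_iR(x_i)\prod_{j\ne i}\frac{\omega x_i-x_j}{x_i-x_j}=\frac1{\omega-1}\sum_i\operatorname*{Res}_{w=x_i}\frac{R(w)}w\prod_j\frac{\omega w-x_j}{w-x_j}.\tag{5}$$

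**Proposition 3.** *Let $\Phi$ be positive and normalized. Then $R=\Phi(\omega x)/\Phi(x)$ is real analytic on the unit circle wherever $\Phi\neq0$. Its germ at $1$ extends holomorphically to $\mathbb H_\omega$, with $|R|\le1$.*

*Proof.* We have $|D\Phi^{\otimes n}|\le n$. So on an arc where $|\Phi|\ge\varepsilon$, the middle expression in (5) is bounded by $n\varepsilon^{-n}$. Its coefficients are rotation invariant, so on a smaller arc the same bound holds for mollifications of $R$.

For smooth $R$, let all $x_i$ tend to $y$. The limit of (5) is the coefficient of $u^{n-1}$ in the Taylor series of
$$\frac1{(1-u)(1-\omega u)}\,R\Big(y\,\frac{1-u}{1-\omega u}\Big).$$
Thus the Taylor coefficients of the mollifications grow at most geometrically, uniformly in $y$ and in the mollifier. Hence $R$ is analytic.

At $y=1$ the displayed coefficient is bounded by $n$. The disc $|u|<1$ corresponds to $\mathbb H_\omega$, and on it $|R|\le4(1-|u|)^{-2}$. Applying this to all powers of $\Phi$ gives $|R|\le1$. $\Box$

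From now on, $l$ ranges over the positive integers prime to $p$. A sequence $(\psi_l)$ is *positive* if, for every $k$, the function $\prod_{\text{cycles}}\psi_{\text{length}}$ is a nonnegative combination of irreducible Brauer characters of $\mathfrak S_k$. By (E), this says that specializing the power sums to $\psi_l$ makes every $T_\lambda$ with $p$-regular $\lambda$ nonnegative.

Tensoring modules shows that products of positive sequences are positive. Restricting projectives to Young subgroups shows the same for sums.

An *exponential sum* is a finite linear combination of functions $l\mapsto a^l$ with $|a|=1$. A nonzero exponential sum does not tend to zero.

**Proposition 4.** *Let $(\psi_l)$ be positive and $H=\exp\sum\psi_lx^l/l$. Then $R=H(\omega x)/H(x)$ is meromorphic in $\mathbb C$, with $|R|\le1$ on $\mathbb H_\omega$ and $|R|=1$ on its boundary. Moreover,*
$$\psi_l=\gamma\,\delta_{l,1}+\sum_ru_r(l)\,r^l,\qquad\gamma\ge0,\qquad|u_r(l)|\le l\,u_r(1).\tag{6}$$
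*Here the $u_r$ are exponential sums, and the numbers $r$ lie in $(0,C_p\psi_1]$ and can accumulate only at $0$.*

*Proof.* The coefficient of $x_1\cdots x_n$ in $H^{\otimes n}$ is $\psi_1^n$. Each $p$-block of $\mathfrak S_n$ makes a nonnegative contribution to it, and $D$ multiplies that contribution by a scalar of modulus at most $n$.

Let $J_n$ be the constant term of $R(w)(\psi_1+(1-\bar\omega)/w)^n$. By (5), the coefficient of $x_1\cdots x_n$ in $DH^{\otimes n}$ is $(\omega^nJ_n-\psi_1^n)/(\omega-1)$. Therefore $|J_n|\le(2n+1)\psi_1^n$. If $\psi_1=0$, then $R=1$. Otherwise the identity
$$\sum_nJ_nu^n=\frac1{1-\psi_1u}\,R\Big(\frac{(1-\bar\omega)u}{1-\psi_1u}\Big)$$
shows that $R$ is holomorphic for $\operatorname{Re}\frac{w}{1-\bar\omega}>-\frac1{2\psi_1}$, with polynomial growth on $\overline{\mathbb H}_\omega$.

The $\psi_l$ are real, so $R(\bar\omega\bar w)\overline{R(w)}=1$. This gives the meromorphic continuation and the boundary modulus. It also shows that the zeros have modulus at least $1/(C_p\psi_1)$. Phragmén–Lindelöf gives $|R|\le1$.

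Thus $R$ is a Blaschke product times $e^{\gamma(\omega-1)w}$ with $\gamma\ge0$. Take $\omega=e^{2\pi i/p}$ and write the zeros as $r_j^{-1}e^{i(\varphi_j-\pi/p)}$, where $0<\varphi_j<\pi$. Expanding $\log R$ gives
$$\psi_l=\gamma\,\delta_{l,1}+\sum_jr_j^l\,\frac{\sin l\varphi_j}{\sin(l\pi/p)}.\tag{7}$$
Grouping equal $r_j$ gives (6). $\Box$

## 4 Polynomials $P_\theta$.

The polynomials $P_\theta$ are palindromic. If $m_1=p$, then $P_\theta(x)=P_{p\theta-p+1}(x^p)$. If $\theta$ is restricted, then $S_\theta$ lies in $|\arg s|<\pi-\pi/p$, so a union of such multisets contains no orbit. In that case also
$$\sum_{s\in S_\theta}s=\prod_j\frac{\sin(m_j\pi/p^j)}{\sin(\pi/p^j)}\ge c_p\,n_\theta,\qquad c_p>0.\tag{8}$$

**Lemma 5.** *Let $s$ be a multiset of $N$ nonzero numbers containing no orbit, and let $P=\prod(1+s_ix)$. Then $c_\mu(P)\ne0$ for some restricted partition with $\mu_1=N$.*

*Proof.* The monomials $x^l$ span $\mathbb C[x]/\prod(x-s_i)$. Otherwise a nonzero recurrent sequence with characteristic roots in $s$ would be supported on multiples of $p$, and its roots would form orbits.

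Choosing a basis among these monomials gives $s_\lambda(s)\ne0$ for a partition with no $\lambda_i+N-i$ divisible by $p$, $1\le i\le N$. By (B), $T_\sigma(s)\ne0$ for some $\sigma$ with the same property. Such a $\sigma$ is $p$-regular and has $N$ nonzero parts. Take $\mu=\sigma'$ and use (D). $\Box$

**Proposition 6.** *The polynomials $P_\theta$ and the basic functions are positive. The distribution generated by a basic function $\Phi$ has first absolute moment at most $M(\Phi)/\sin(\pi/p)$.*

*Proof.* For $m\le p$, the simple $SL_2$-module of highest weight $m-1$ is tilting, and so are the summands of its tensor powers. An indecomposable tilting character of $SL_2$ is nonnegative at $e^{\pi i/p^j}$. Indeed, if its highest weight is below $p^j-1$, all its Weyl factors are positive there. Otherwise it is divisible by the $j$th Steinberg character, which vanishes there. By (E), the power sums of $[m]_j$ form a positive sequence, and hence so do those of $S_\theta$.

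Let $\theta$ be restricted and $N=n_\theta$. We have shown that $c_\nu=c_\nu(P_\theta)\ge0$ for restricted partitions $\nu$. Take $\mu$ from Lemma 5. For any partition $\lambda$, restriction to a Levi subgroup with two large factors gives
$$c_\mu c_\lambda=\sum_{\nu_1\le N}c_\nu\,[L_\nu:L_\mu\boxtimes L_\lambda].$$
If $\nu$ is not restricted, its lowest digit has first entry at most $N-p$. By (A), the same then holds for the lowest digits of the factors in its restriction. So only restricted $\nu$ contribute, and $c_\lambda\ge0$.

Positivity of $P_\theta(bx)$ follows by homogeneity, and that of $e^{\gamma x}$ from tensor powers of the natural module. The mean of $P_\theta(bx)/P_\theta(b)$ is $\sum bs/(1+bs)\le n_\theta b/\sin(\pi/p)$. Lemma 2(i) finishes the proof. $\Box$

Write $[m]=[m]_1$. A *string* is a set $[m]u$ with $m<p$ and $|\arg u|<\pi/p$. It consists of the $m$ points of an orbit nearest to the positive axis.

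**Lemma 7.** *Let $s=\bigcup_{m<p}\bigcup_{u\in U_m}[m]u$ be a finite union of strings whose power sums form a positive sequence. Then each polynomial $\prod_{u\in U_m}(1+u^px)$ is positive.*

*Proof.* By the Clebsch–Gordan rule, after deleting orbits $[m][m']$ is a union of sets $[m'']$ with $m''<p$. The set $[1]$ occurs once if $m=m'$, and not at all otherwise. Replacing $s$ by $[m]s$, we need only treat $U_1$.

Fix a partition $\nu$ of $w$. We must prove $T_\nu(U_1^p)\ge0$. By adjoining strings $[m]y$ with $y>0$, and letting $y\to0$ at the end, we may assume that $|U_m|>2w+1$ for all $m$.

Let $N=|s|$ and $n_i=\sum_{m\ge i}|U_m|$. Display partitions on the abacus by the beads $\lambda_j+N-j$, $j\ge1$, and let runner $i$ be the residue class $p-i$. Let $\kappa$ be the core with $n_i$ nonnegative beads on runner $i$. Its block of weight $w$ is a RoCK block. Encode $s_\lambda$ in this block by $\prod s_{\lambda^i}(X_i)$, where $(\lambda^i)$ is the $p$-quotient. Writing $\mathsf p_k$ for power sums, we claim that
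$$T_{\kappa+p\nu}\ \text{ is encoded by }\ T_\nu\big|_{\mathsf p_k\,\mapsto\,\mathsf p_k(X_1)-(-1)^k\mathsf p_k(X_2)}.\tag{9}$$
This is a case of Turner's decomposition formula [14]. Here is a direct argument.

Moves on different runners occur in disjoint ranges of positions, so $|\lambda^1|+\dots+|\lambda^i|$ is monotone in dominance. In the conjugate block, the partitions whose quotient lies on the second emptiest runner are $p$-regular. By monotonicity, their projectives involve only the two emptiest runners. Twisting by sign gives indecomposable projectives in our block which involve only $X_1,X_2$, as many as there are partitions of $w$.

These projectives vanish on $p$-singular classes. By the Murnaghan–Nakayama rule they are killed by all $\mathsf p_k^\perp(X_1)+(-1)^k\mathsf p_k^\perp(X_2)$, so they are polynomials in the differences appearing in (9). In particular they are nonzero at $X_2=0$, and so they are precisely the $T_{\kappa+p\nu}$. Their value at $X_2=0$ is $T_\nu$, by (C) and (D) applied to the first $w$ rows. This proves (9).

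We now evaluate at $s$. The points of a string $B$ have a common $p$th power $z_B$. Assume first that the $z_B$ are distinct. In the alternant for $s_\lambda(s)$, the columns of runner $i$ have entries $x^{p-i}z_B^k$. Multiply the rows of each $B$ by the inverse of $(x^{p-i})_{x\in B,\,i\le|B|}$. The matrix becomes block triangular, with diagonal blocks $(z_B^k)_{|B|\ge i}$. Thus, with $Z_i=\{z_B:|B|\ge i\}$,
$$s_\lambda(s)=s_\kappa(s)\prod_is_{\lambda^i}\big((-1)^{i-1}Z_i\big).$$
Up to a nonzero constant and a monomial, $s_\kappa(s)$ equals
$$\prod_{B<B'}\frac{(z_B-z_{B'})^{\min(|B|,|B'|)}}{\prod_{x\in B,\,x'\in B'}(x-x')}.$$
When $z_B=z_{B'}$, the two strings are nested. So these formulas extend by continuity, and $s_\kappa(s)$ never vanishes.

By (9), $T_{\kappa+p\nu}(s)=s_\kappa(s)\,T_\nu(U_1^p)$. Both $T_{\kappa+p\nu}$ and $s_\kappa$ are projective, so $T_\nu(U_1^p)\ge0$. $\Box$

**Proposition 8.** (i) *A positive polynomial with constant term $1$ and all roots on the unit circle is a product of polynomials $P_\theta$.*

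(ii) *A positive sequence which is an exponential sum consists of the power sums of a finite union of $S_\theta$ with restricted $\theta$.*

*Proof.* Let $\psi_l=\sum n_aa^l$ be positive. The function $R$ of Proposition 4 has order $n_a-n_{\bar\omega a}$ at $1/a$. So $n_a-n_{a'}$ is a nonnegative integer whenever $a,a'$ lie in one orbit and $\operatorname{Re}a\ge\operatorname{Re}a'$. Orbits do not contribute to $\psi_l$. Hence $\psi$ is the power sum sequence of a union of strings, to which Lemma 7 applies.

Multiplying $[m]$ by the principal $p$th roots of $S_\theta$ gives $S_{(m-1+\theta)/p}$. So (ii) follows from (i).

For (i), the same argument gives $P(x)=P^0(x)Q(x^p)$, where $P^0$ comes from a union of strings. Take $\mu$ from Lemma 5 for $P^0$. Since $\mu_1=\deg P^0$ and $\mu_n=0$, the function $C_\mu[(P^0)^{\otimes n}]$ is a nonzero constant. Therefore $Q$ is positive.

We now use induction on the degree, for $Q$ and for the polynomials of Lemma 7. The degree fails to drop only if $Q=1$ and all strings are singletons. In that case the arguments are multiplied by $p$ and stay in $(-\pi,\pi)$. This can recur only finitely often, unless $P$ is a power of $1+x$. $\Box$

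## 5 Frobenius factors.

**Lemma 9.** *Let $\Phi$ be positive and normalized. Along a subsequence there are restricted weights $\mu_n$ such that the random weights of $L_{\mu_n}$ and $C_{\mu_n}[\Phi^{\otimes n}]$ converge to infinite exchangeable sequences. If $A,B$ are independent de Finetti components of these sequences, then almost surely they are positive and $A(x)B(x^p)=\Phi(x)$.*

*Proof.* Choose a summand of (3) with probability equal to its value at $1$. Given $\mu$, the random weight is $Y+pZ$, with $Y,Z$ independent and exchangeable. By the law of large numbers, we can fix $\mu=\mu_n$ so that the empirical distribution of the coordinates of $Y+pZ$ tends in probability to the law generated by $\Phi$. By exchangeability, these coordinates become independent with that law.

Independent summands of a tight sequence are tight after centering. We center by adding a multiple of $(p,\dots,p)$ to $\mu_n$. Now pass to a subsequence, and use Lemma 2 and uniqueness in de Finetti's theorem. $\Box$

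**Proposition 10.** *Let $\Phi_0$ be basic and $\Xi$ continuous, with $\Xi(1)=1$. If $\Phi_0(x)\Xi(x^p)$ is positive, then so is $\Xi$.*

*Proof.* Apply Lemma 9 to $\Phi_0$. All coefficients are nonnegative, so $A$ and $B$ are holomorphic in $\mathbb C^\times$, and $\log|B(z)|\le C(|z|^{1/p}+|z|^{-1/p})$. Since $\Phi_0$ has no orbit of zeros, $B$ has no zeros. Hence $B=z^c$, and $c$ is not random because $A$ and $B$ are independent.

By Lemma 1, $C_{\mu_n}[\Phi_0^{\otimes n}]\,\Xi^{\otimes n}$ is positive. Normalize it, set all but $k$ variables equal to $1$, and let $n\to\infty$. By Lemma 2(i), the limit $(z^c\Xi)^{\otimes k}$ is positive. $\Box$

**Proposition 11.** *A normalized positive series has finitely many zeros on the unit circle.*

*Proof.* The factorizations $\Phi=A(x)B(x^p)$ into normalized positive series form a compact set modulo monomial shifts. Choose one maximizing $\int|A|^2$.

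Suppose that $A$ vanishes on an orbit on the circle, with $p$th power $z_0$. By Lemma 1 and continuity, every $C_\mu[A^{\otimes n}]$ vanishes at $(z_0,\bar z_0,1,\dots,1)$. Lemma 9 then gives $A=A'(x)B'(x^p)$ with $\mathbb E|B'(z_0)|^2=0$. So $B'$ is not a monomial, and $\int|A'|^2>\int|A|^2$, a contradiction.

Thus every point of the circle has a rotate by a power of $\omega$ at which $A\ne0$. By Proposition 3, $A$ is locally an analytic function times a nonvanishing one. As $A(1)=1$, it has finitely many zeros.

Repeating this gives $\Phi=\prod_{j<J}A_j(x^{p^j})\cdot B_J(x^{p^J})$, where each $A_j$ has finitely many zeros. Choose $J$ so that an interval shorter than $p^J$ carries more than half the mass of $\Phi$. Then $B_J$ has a coefficient exceeding $1/2$, and so has no zeros on the circle. $\Box$

## 6 Norms.

In this section $\Phi$ is positive and normalized. Put $N_l\Phi(z)=\prod_{x^l=z}\Phi(x)$.

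**Proposition 12.** *The function $(N_l\Phi)^{\otimes n}$ is summable. For each $\lambda$, the sequence $l\mapsto c_\lambda(N_l\Phi)$ is positive.*

*Proof.* Regard $\Phi^{\otimes nk}$ as a nonnegative combination of modules, and restrict it to $\mathbf G_n\wr\mathfrak S_k$. The composition factors lying over $L_\lambda^{\boxtimes k}$ have the form $L_\lambda^{\boxtimes k}\otimes E$, with $E$ a simple $\mathfrak S_k$-module. Let $\chi$ be the resulting nonnegative combination of the Brauer characters of these $E$.

Let $\sigma\in\mathfrak S_k$ be $p$-regular, with cycle lengths $l_1,l_2,\dots$. Let $t$ be diagonal, with products $z^1,z^2,\dots$ along the cycles. The Brauer character at $\sigma t$ is $\prod_j(N_{l_j}\Phi)^{\otimes n}(z^j)$.

Now compute it from the composition factors for $\mathbf G_n^k\rtimes\langle\sigma\rangle$. A factor whose $\mathbf G_n^k$-constituents are not $\sigma$-stable contributes zero. Any other factor contributes a root of unity times a product $\prod_jL_{\mu^j}(z^j)$. The series converges absolutely, and the coefficient of $\prod_jL_\lambda(z^j)$ is $\chi(\sigma)$. A single cycle gives summability. Lemma 1 then gives $\chi(\sigma)=\prod_jc_\lambda(N_{l_j}\Phi)$. $\Box$

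Let $\mathbb K$ be the field of formal sums $\sum_{r>0}a_r\langle r\rangle$, with $a_r$ real and with finitely many terms above each $\varepsilon>0$. Multiplication is given by $\langle r\rangle\langle r'\rangle=\langle rr'\rangle$. The absolute value of a sum is its largest $r$, and its sign is that of the corresponding coefficient. This is a complete non-archimedean ordered field. *Evaluation* means replacing $\langle r\rangle$ by $r$.

Laurent series over $\mathbb K$ will have coefficients tending to zero. For them $c_\lambda$, $C_\mu$ and positivity are defined as before, using the order of $\mathbb K$. Call such a series *admissible* if it equals
$$P(x)\exp\sum_{k\ne0}b_kx^k,\qquad|b_k|<1,\quad b_k\to0,\qquad l\,b_{lk}=\sum_r\beta_{k,r}(l)\langle r^l\rangle.\tag{10}$$
Here $P$ is a real polynomial with constant term $1$ and roots on the unit circle. The $\beta_{k,r}$ are exponential sums, and for each $k$ the numbers $r$ can accumulate only at $0$.

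**Proposition 13.** *There is a series $\hat\Phi$ which is a product of a monomial $\langle r_0\rangle x^c$ and a positive admissible series, with the following properties. Its evaluation converges absolutely on the unit circle, and the evaluation of $N_l\hat\Phi$ is $N_l\Phi$ for every $l>1$.*

*Proof.* Apply (6) to the sequences of Proposition 12, obtaining exponential sums $u_{\lambda,r}$. Only finitely many pairs $(\lambda,r)$ have $r>\varepsilon$, because $r\le C_p\,c_\lambda(\Phi)$. Also
$$\sum_\lambda\sum_{r\le\varepsilon}|u_{\lambda,r}(l)|\,r^l\dim L_\lambda\le l\,\varepsilon^{l-1}.$$
So for $l>1$ we have a convergent expansion
$$(N_l\Phi)^{\otimes n}=\sum_rr^l\sum_\lambda u_{\lambda,r}(l)L_\lambda,$$
which is also an asymptotic expansion as $l\to\infty$. Such expansions can be multiplied, and their coefficients are unique as exponential sums. Therefore identities between them hold formally for every $l$, *including $l=1$*.

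For $n=1$, set $\hat\Phi_l=\sum u_{k,r}(l)\langle r^l\rangle z^k$ and $\hat\Phi=\hat\Phi_1$. Comparing with the expansion for general $n$ gives $c_\lambda(\hat\Phi)=\sum_ru_{\lambda,r}(1)\langle r\rangle\ge0$. The identity $N_mN_l\Phi=N_{ml}\Phi$, for fixed $m$ prime to $p$, gives $N_m\hat\Phi=\hat\Phi_m$. This proves positivity and the assertions about evaluation.

By Proposition 11, $N_l\Phi\ne0$, so $\hat\Phi\neq0$. Write its leading part as $\langle r_0\rangle x^cP(x)$ with $P(0)>0$. The coefficients of $N_lP$ are exponential sums. So the extreme coefficients of $P$ equal $1$, and so does its Mahler measure. Its roots therefore lie on the unit circle.

Divide $\hat\Phi$ by the monomial. Then $N_l\hat\Phi=N_lP+O(\rho^l)$ for some $\rho<1$. By Weierstrass preparation, $\hat\Phi$ is a monic polynomial reducing to $P$, times a unit reducing to $1$. Let $y$ be a root of this polynomial in an extension of $\mathbb K$, and let $y_0\in\mathbb C$ be its residue. Since $N_l\hat\Phi(y^l)=0$,
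$$|y-y_0|^{\deg P}\le|N_lP(y^l)|\le\rho^l$$
for all $l$. Hence $y=y_0$, and $\hat\Phi=P\exp\sum b_kx^k$.

Divide each coefficient of $\langle r^l\rangle$ in $N_l\hat\Phi$ by $N_lP$. The leading coefficient of $N_lP$ is $\pm1$, so the quotients again have exponential sums as coefficients. The same holds after taking the logarithm, which is $l\sum_kb_{lk}z^k$. This gives (10). It also gives $|b_0|\le\rho^l$ for all $l$, so $b_0=0$. $\Box$

## 7 Positive Laurent series.

The next lemma isolates one circle of zeros. It uses $C_\lambda$ rather than $c_\lambda$, so that unknown factors depending on $x^p$ will do no harm.

**Lemma 14.** *Let $0<\rho<1$ and $F=\Pi\exp\sum_{k\ne0}b_kx^k$, where $|b_k|\le\rho^{|k|}$. Suppose that $\Pi$ is a finite product of factors $P_\theta(\langle r\rangle x^{\pm1})$, with $\theta$ restricted and $\rho<r\le1$. Let $\beta_k$ be the coefficient of $\langle\rho^k\rangle$ in $b_k$, and put $g=\exp\sum_{k>0}\beta_kx^k$.*

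*For each restricted partition $\nu$ there are restricted weights $\lambda$, with $n$ arbitrarily large, such that*
$$C_\lambda[F^{\otimes n}]=\langle t\rangle\big(a\,c_\nu(g)+\eta+G\big).$$
*Here $t,a>0$ are real, $\eta\in\mathbb K$ has $|\eta|<1$, and the coefficients of $G$ have absolute value at most $\rho^p$.*

*Proof.* Let $V$ be the Newton polygon of $\Pi$, extended by two infinite edges of slopes $\pm\log(1/\rho)$. It is convex, and the coefficient of $x^k$ in $F$ has absolute value at most $e^{-V(k)}$.

Collect the coefficients of $\langle e^{-V(k)}\rangle x^k$ along an edge. Up to a shift of exponents, a finite edge gives a product of restricted $P_\theta$, and the right infinite edge gives $g$.

For each finite edge take a partition from Lemma 5; its coefficient is strictly positive by Proposition 6. For the right infinite edge take $\nu$. Shift each partition by the left endpoint of its edge, and concatenate these segments in decreasing order. The result is a restricted weight $\lambda$. We are free to append zeros to any of the partitions.

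Put $V(\lambda)=\sum V(\lambda_i)$. The coefficient $c_\lambda(F)$ is an integer combination of the coefficients of $x^\mu$ in $F^{\otimes n}$, over $\mu$ dominating $\lambda$. By convexity, $|c_\lambda(F)|\le e^{-V(\lambda)}$. This bound holds for every dominant weight.

For $\mu$ dominating our $\lambda$, the equality $V(\mu)=V(\lambda)$ means that $\sum(\mu_i-k)_+=\sum(\lambda_i-k)_+$ at every vertex $k$. Equivalently, $\mu$ has the same segment sums as $\lambda$, and its entries lie on the same edges. By (C), the coefficient of $\langle e^{-V(\lambda)}\rangle$ in $c_\lambda(F)$ is the product of the coefficients for the segments. This product is $a\,c_\nu(g)$ with $a>0$.

It remains to arrange that
$$V(\lambda+p\sigma)\ge V(\lambda)+p\log(1/\rho)\tag{11}$$
for all dominant $\sigma\ne0$. Let $[k_-,k_+]$ be the set where $V$ is minimal. Append zeros so that $\lambda$ has very many entries equal to $k_+$, and very many equal to $k_-$.

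Then every nonempty initial partial sum of $V(\lambda_i+p)-V(\lambda_i)$ is at least its first term, which is $p\log(1/\rho)$. Indeed, the negative terms are fixed in number and come after all the entries $k_+$. The same bound holds for the final partial sums of $V(\lambda_i-p)-V(\lambda_i)$. Convexity and summation by parts, applied to the positive and negative parts of $\sigma$, give (11). $\Box$

**Proposition 15.** *For a positive admissible series (10), $P$ is a product of polynomials $P_\theta$. Each of the power series $\exp\sum_{\pm k>0}b_kx^k$ is a product of factors $P_\theta(\langle r\rangle x^{\pm p^j})$, with $\theta$ restricted, $r<1$ and $j\ge0$.*

*Proof.* Call the series $W$. Its leading part $P$ is positive. By Proposition 8(i), it is a product of $P_\theta$. Write $P=P^0(x)Q(x^p)$, where $P^0$ collects the restricted factors.

We treat the numbers $r$ occurring in the $\beta_{\pm1,r}$ in decreasing order. Let $\rho$ be the next one. Suppose that those above $\rho$ have been absorbed, together with $P^0$, into a product $\Pi$ as in Lemma 14. Then
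$$W=F(x)\,\Xi(x^p),\qquad F=\Pi\exp\sum_\pm\sum_l\frac{x^{\pm l}}l\sum_{r\le\rho}\beta_{\pm1,r}(l)\langle r^l\rangle,$$
where $\Xi$ has leading part $Q$. In particular $\Xi(1)>0$.

The function $C_\lambda[W^{\otimes n}]=C_\lambda[F^{\otimes n}]\,\Xi^{\otimes n}$ is nonnegative at $1$. So Lemma 14 gives $c_\nu(g)\ge0$ for all restricted $\nu$. By (D) and (E), the exponential sum $(-1)^{l-1}\beta_{1,\rho}(l)$ is a positive sequence. By Proposition 8(ii), it is accounted for by finitely many restricted factors $P_\theta(\langle\rho\rangle x)$. The substitution $x\mapsto x^{-1}$ handles $\beta_{-1,\rho}$. This completes the step.

In the limit, $W=F_0(x)\Xi(x^p)$, where $F_0$ is a convergent product of restricted factors. The series $\Xi$ is admissible, as is seen by expanding the logarithms of these factors.

Apply Lemma 14 to $F_0$, with $\nu$ empty and $\rho$ small, and set all but $m$ variables equal to $1$. We find that $\Xi^{\otimes m}$ differs from a positive function by at most $\rho^p$. Letting $\rho\to0$ shows that $\Xi$ is positive. Now repeat the argument with $\Xi$. Each $b_k$ is accounted for after finitely many repetitions. $\Box$

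**Theorem 16.** *The normalized positive Laurent series are exactly*
$$\Phi(x)=x^c\prod_{j\ge0}\Phi_j(x^{p^j}),$$
*where $c\in\mathbb Z$, the $\Phi_j$ are basic, and $\sum_jM(\Phi_j)<\infty$.*

*Proof.* These series are positive by Proposition 6 and Lemma 2(i).

Conversely, let $\Phi$ be positive and normalized, and factor $\hat\Phi$ by Proposition 15. All factors have nonnegative coefficients, and the evaluation of $\hat\Phi(1)$ is finite. By (8), $\sum n_\theta r<\infty$. So the evaluation $\Phi^\circ$ of $\hat\Phi$ is a constant times a product of the required form, with all $\gamma^\pm$ equal to zero. It has finitely many zeros on the unit circle.

By Proposition 13, $N_l(\Phi/\Phi^\circ)=1$ off a finite set, for each $l>1$. Taking $l$ to be a large prime shows that $\Phi/\Phi^\circ$ extends to a continuous nonvanishing function. Since $N_l$ preserves winding numbers, $\Phi/\Phi^\circ=e^h$ with $h$ continuous, and we may take the Fourier coefficients of $h$ real.

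The same identity shows that these coefficients vanish at the nonzero multiples of every $l>1$. Hence
$$h\sim h_0+\sum_{j\ge0}\big(\gamma_j^+x^{p^j}+\gamma_j^-x^{-p^j}\big).$$
So $x^{-c}\Phi=\Phi_0(x)\Xi(x^p)$, where $\Xi$ is continuous and $\Phi_0$ has the form (1) with real $\gamma_0^\pm$.

The ratio in Proposition 3 is
$$\exp\big(\gamma_0^+(\omega-1)x+\gamma_0^-(\bar\omega-1)/x\big)$$
times a convergent product of finite Blaschke products on $\mathbb H_\omega$. Dividing by the latter preserves the bound $1$. This forces $\gamma_0^\pm\ge0$, so $\Phi_0$ is basic.

By Proposition 10, $\Xi$ is positive, and by induction all $\gamma_j^\pm\ge0$. Their sum is finite because $h$ is continuous. $\Box$

## 8 Brauer characters of $G_\infty$.

We now allow weights in $\mathbb Z[1/p]$, with the discrete topology, and simple modules twisted by negative powers of Frobenius. These are still modules for $G_n$, and Lemma 2(i),(ii) hold with the same proofs. A normalized positive series $\Phi$ with exponents in $\mathbb Z[1/p]$ defines a Brauer character
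$$f_\Phi(g)=\prod_{\zeta\in\operatorname{spec}g}\Phi(\zeta).$$
It does not change if a factor $\Psi(x)$ of $\Phi$ is replaced by $\Psi(x^q)$.

**Lemma 17.** *Every $f_\Phi$ has the form (2).*

*Proof.* For integer exponents this follows from Theorem 16, by reducing $j$ modulo $d$.

For the general case we first note that there are an arc $I$ of the circle and $\varepsilon>0$ such that
$$|\Psi|\le e^{-\varepsilon M(\Psi)}\ \text{ on }I\ \text{ for all basic }\Psi.\tag{12}$$
Let $\omega=e^{2\pi i/p}$, and let $x$ be on the circle near $1$. A Blaschke factor for $\mathbb H_\omega$ with zero $b^{-1}e^{i(\varphi-\pi/p)}$, $b\le1$, has modulus at most $e^{-\varepsilon' b\sin\varphi}$ at $x$. By (7) and (8), $|P_\theta(b\omega x)/P_\theta(bx)|\le e^{-\varepsilon n_\theta b}$. The factors in $x^{-1}$ have the same moduli on the circle, and the exponential factors are immediate. This proves (12), with $I$ an arc about $\omega$.

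Let $X$ have generating function $\Phi$, and let $X^K$ be $X$ conditioned to lie in $q^{-K}\mathbb Z$. Then $X^K\to X$ in total variation. By Lemma 2(iii) and Theorem 16, $X^K$ is a constant plus $\sum_jp^jY_j^K$. Here $j\in\mathbb Z$, and the $Y_j^K$ are independent with basic generating functions $\Phi_j^K$.

There is a neighbourhood $U$ of $1$ in the compact dual of $\mathbb Z[1/p]$ such that, for large $K$ and all $\chi\in U$,
$$\prod_j|\Phi_j^K(\chi(p^j))|=|\mathbb E\chi(X^K)|\ge1/2.$$
For $\chi$ uniform in $U$, the law of $\chi(p^j)$ tends to the uniform law as $|j|\to\infty$, by the Riemann–Lebesgue lemma. Averaging logarithms and using (12), we find $J$ such that $\sum_{|j|>J}M(\Phi_j^K)$ is bounded in $K$.

Each $Y_j^K$ with $|j|\le J$ is tight after centering, being an independent summand of a tight sequence. With Proposition 6, it follows that $\sum_jp^{\,j\bmod d}\,Y_j^K$ is tight after centering. Choose the integer centering constants modulo $q-1$ so that the Brauer character is that of $X^K$. A subsequential limit is a positive series with integer exponents which defines $f_\Phi$. $\Box$

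**Proposition 18.** *Every extreme Brauer character $f\ne\delta$ equals some $f_\Phi$.*

*Proof.* By (A), $f|_{G_n}$ is the restriction of a normalized positive function on $\mathbf G_n$. Restrict successively to $\mathbf G_m\times\mathbf G_1^{n-m}$, choosing composition factors with probability proportional to dimension. This gives highest weights $\lambda^{(m)}$ and an exchangeable weight $(X_1,\dots,X_n)$. Given $\lambda^{(m)}$ and $X_{m+1},\dots,X_n$, the vector $(X_1,\dots,X_m)$ is a random weight of $L_{\lambda^{(m)}}$.

Take an ultraproduct over $n$, with its Loeb measure. We obtain an exchangeable sequence of hyperintegers $X_1,X_2,\dots$ such that $f(g)=\mathbb E\prod\zeta_i^{X_i}$, where the $\zeta_i$ are the eigenvalues of $g$.

*Step 1: there are finitely many nonzero digits.* Fix $m\ge3$, and let $I_m$ be the set of positions of the nonzero digits of $\lambda^{(m)}$. Call a hyperinteger *sparse* if it is a finite sum of terms $\pm p^i$. The $p$-adic digit string of a sparse number changes value only finitely often. If $I_m$ is finite, then by (4) all $X_j-X_k$ with $j,k\le m$ are sparse.

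Suppose that $I_m$ is infinite, and reveal the summands of (4) in increasing order. Apply $(*)$ to the root $e_1-e_3$. At each $i\in I_m$, digit $i$ of $X_1-X_2$ differs from the preceding digit with conditional probability at least $\varepsilon_m$. So almost surely $X_1-X_2$ is not sparse. Also, if the $\zeta_i$ are not all equal, then by $(*)$ each nonzero digit contributes a factor of modulus bounded away from $1$ to the conditional expectation of $\prod\zeta_i^{X_i}$. This expectation is therefore zero.

Thus the event that $I_m$ is finite does not depend on $m$, and its complement contributes a multiple of $\delta$ to $f$. Since $f\neq\delta$ is extreme, all $I_m$ are finite almost surely.

*Step 2: untwisting.* A *galaxy* is a class of positions at finite distance from each other. A sparse number $Z$ splits uniquely and additively as $\sum_\Gamma Z^\Gamma$, where $Z^\Gamma$ collects the terms with positions in the galaxy $\Gamma$.

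For each $\Gamma$ meeting $I_m$, choose $k_\Gamma\in\Gamma$ as follows. Take the $p$-adic order of the first nonzero $(X_j-X_{m+1})^\Gamma$, $j>m+1$. If there is none, take the least element of $I_m\cap\Gamma$. In both cases round down to a multiple of $d$.

Move each digit of $\lambda^{(m)}$ from its position $i\in\Gamma$ to $i-k_\Gamma$, and reduce the power of the determinant modulo $q-1$. We get a module with weights in $\mathbb Z[1/p]$ and the same restriction to $G_m$. The shifts depend only on $\lambda^{(m)},X_{m+1},\dots$. So the new random weight $\tilde X$ has a positive generating function, and
$$\tilde X_1-\tilde X_2=\sum_\Gamma p^{-k_\Gamma}(X_1-X_2)^\Gamma.\tag{13}$$

We claim that the law of (13) does not depend on $m$. Consider a galaxy for which the second rule was used, so that $(X_j-X_{m+1})^\Gamma=0$ for all $j>m$. Then almost surely at most one $j\le m$ has $(X_j-X_{m+1})^\Gamma\neq0$. Indeed, for each of the finitely many galaxies occurring in $X_j-X_{m+1}$, the sequence $(X_i-X_{m+1})^\Gamma$, $i\ne j,m+1$, is exchangeable. If it is eventually zero, it is identically zero.

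Consequently every weight of the product of the digits in $\Gamma$ is a fixed constant vector plus a vector with at most one nonzero entry. This entry is the same for all weights, because their sums agree. By $(*)$ it equals $\pm p^i$, where $i=\min(I_m\cap\Gamma)$.

So whenever $\Gamma$ contributes to (13), the number $k_\Gamma$ is determined by $X_1,X_2,X_{m+1},X_{m+2},\dots$ through a rule not involving $m$. The claim follows by exchangeability.

*Step 3: passing to the limit.* Condition on $\tilde X_m$. Subtract from the other coordinates the number $t\in(q-1)\mathbb Z[1/p]$ for which $\tilde X_m-t\in\{0,\dots,q-2\}$. This preserves positivity and the restriction to $G_{m-1}$. By Step 2, the resulting coordinates are tight as $m\to\infty$.

Take a subsequential limit and apply Lemma 2(i),(ii). Then $f$ is a mixture of characters $f_\Phi$. Being extreme, it is one of them. $\Box$

**Theorem 19.** *The extreme Brauer characters of $GL(\infty,q)$ in characteristic $p$ are $\delta$ and the functions (2). Distinct parameters $(c,\Phi_0,\dots,\Phi_{d-1})$ give distinct characters, all different from $\delta$.*

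*Proof.* The listed functions are Brauer characters by Proposition 6. They include all extreme ones by Lemma 17 and Proposition 18.

Each of them satisfies $f(g\oplus g^{-1})=|f(g)|^2$. By Choquet's theorem, any Brauer character is a mixture $\mathbb Ef'$ of extreme ones. If $f$ satisfies this identity, then $|\mathbb Ef'(g)|^2=\mathbb E|f'(g)|^2$ for all $g$. So $f'=f$ almost surely, and $f$ is extreme.

For uniqueness, let $\Phi=x^c\prod_{j<d}\Phi_j(x^{p^j})$, and let $\Phi'$ be a second such product with $f_\Phi=f_{\Phi'}$. Put $\Psi=\Phi/\Phi'$ and
$$u(w)=\prod_{t\ge1}\Psi(e^{w/q^t}).$$
This function is meromorphic in $\mathbb C$, with $u(0)=1$ and $u(qw)=\Psi(e^w)u(w)$.

Let $w_n=2\pi i/(q^n-1)$ with $n\ge2$. The numbers $e^{q^tw_n}$, $0\le t<n$, are the eigenvalues of a Singer cycle $g_n\in G_n$. The zeros of $\Phi$ on the circle have orders dividing twice a power of $p$. Hence $f_\Phi(g_n)\ne0$, and in particular $f_\Phi\ne\delta$. Moreover,
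$$u(w_n+2\pi i)=u(q^nw_n)=\frac{f_\Phi(g_n)}{f_{\Phi'}(g_n)}\,u(w_n)=u(w_n).\tag{14}$$
As $w_n\to0$, the identity theorem shows that $u$ is $2\pi i$-periodic. Thus $\Psi(x)=v(x^q)/v(x)$ with $v$ meromorphic in $\mathbb C^\times$.

By the product formula, the divisor of $v$ is symmetric under conjugation, has arguments in $\pi\mathbb Z[1/p]$, and avoids the positive axis. The largest argument in $S_\theta$ is $\pi\theta$, and it occurs once. So on each circle this divisor is uniquely a finite integer combination of the divisors of $P_\theta(bx^{p^j})$, with $\theta$ restricted and $b>0$.

Fix $(\theta,b)$, and let $v_j$ and $\psi_j$ be the corresponding multiplicities in $v$ and $\Psi$. For $j<d$, the equation $\Psi=v(x^q)/v(x)$ gives $v_{j+td}=-\psi_j$ for all $t\ge0$. Since $v$ is meromorphic near the unit circle, $\psi_j=0$. So $\Phi$ and $\Phi'$ have the same polynomial factors, and $v=x^ae^h$ with $h$ holomorphic.

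The coefficient of $x^{\pm p^jq^t}$ in $h$ is minus the difference of the two parameters $\gamma_j^\pm$, for every $t\geq0$. These coefficients tend to zero, so the parameters agree. Finally, $c-c'=a(q-1)$. $\Box$

Positivity on Brauer characters is a weaker requirement than positive definiteness, and (2) shows that it admits a continuum of new characters. Nevertheless, among the exponential functions studied in [8, Section 6], it selects the same ones.

**Corollary 20.** *The function $z^{\,n-r(g)}$ is a Brauer character of $G_\infty$ if and only if $z=0$ or $z=q^{-k}$ for an integer $k\ge0$.*

*Proof.* These values give $\delta$ and $\sigma_k$. Conversely, such a character is multiplicative under direct sums, hence extreme. If $z\ne0$, it equals $f_\Phi$ with $\Phi=x^c\prod_{j<d}\Phi_j(x^{p^j})$.

Form the entire function $u(w)=\prod_{t\ge1}\Phi(e^{w/q^t})$, and let $k$ be its order of vanishing at $2\pi i$. As in (14),
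$$z^n=\frac{u(w_n+2\pi i)}{u(w_n)}\sim C\,q^{-kn},\qquad C\ne0.$$
Hence $z=q^{-k}$. $\Box$
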